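\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\e}{\epsilon}
\newcommand{\E}{{\cal E}}
\newcommand{\poly}{{\rm poly}}
\begin{document}
\title{Delayed reduction of amplitudes and the cost of simulating quantum evolution of small entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ozhigov proposed to simulate quantum evolution by nulling all amplitudes below a fixed grain. We show that entropy determines how fine the grain must be, and that the nulling should be done rarely. Suppose that a process has $T$ steps, which may include measurements, and that the Shannon entropy of its exact state never exceeds $S$. Then its Born distribution can be sampled within $\delta$ in time $2^{O(\sqrt{TS}/\delta)}$, up to polynomial factors. A square root law also holds for the von Neumann entanglement entropy in a hierarchy of subsystems. For a chain of length $n$ evolved for time $t$, the exponent falls to $(ntS/\delta^2)^{1/3}$. In particular, sublinear growth of entanglement in one dimension implies subexponential simulation of local observables. The square root law is unconditionally optimal for query algorithms and for communication protocols. The exponents for hierarchies and chains are optimal unless general circuits of the corresponding kind can be simulated in subexponential time. Nulling after every gate, as originally proposed, is quadratically worse in the exponent.
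\end{abstract}

\section{Introduction}

The algorithmic approach of Ozhigov \cite{Oz} rests on one operation, called reduction. After each step of an evolution, the amplitudes of modulus less than a grain $\e$ are replaced by zero. At most $1/\e^2$ terms survive, so a classical computer can follow the reduced evolution through unitary gates and measurements alike. That paper argues that the reduced evolution obeys Born's rule, and supposes that it accounts for all observed physics. It gives no bound on the distance between the reduced and exact evolutions. We ask which property of the exact evolution makes this distance small, and how fine a grain is then needed.

Truncation has since become a standard numerical tool, both in a fixed basis \cite{MEPC} and in the Schmidt basis \cite{Vi}. The best randomized truncation of a single pure state is known \cite{HLW}. Efficient simulation is guaranteed when the entangled blocks or the Schmidt ranks stay small \cite{JL,Vi,SDV}. Without such a promise, the general bounds are exponential in the number of gates crossing a cut \cite{Jo,MS}, or in the evolution time of a chain \cite{Os}.

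The quantity that physicists usually estimate is the von Neumann entropy, and here the situation is different. R\'enyi entropies of order less than one control the approximation of a state by matrix product states \cite{VC}, but bounded von Neumann entropy is not known to give polynomial bond dimension \cite{SWVC}.\footnote{It does give approximations of the local properties of a single state \cite{Hu,DB}. The corresponding questions for Heisenberg operators are studied in \cite{Do}. For monitored dynamics, simulability under a von Neumann area law is put forward in \cite{Na} as an expectation based on practice.} Linear growth of this entropy obstructs matrix product methods \cite{SWVoC}. Van den Nest showed that small entropy is no guarantee in the other direction: universal quantum computation is possible with arbitrarily small inverse polynomial entanglement \cite{VdN}. He suggested that an \emph{integrated} entanglement might be the better measure of computational power.

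We prove a quantitative form of that suggestion. Let $\E$ be the entanglement entropy summed over the gates and the cuts that they cross. At accuracy $\delta$, the logarithm of the simulation time is
$$
O\big((\E/\delta^2)^{1/2}\big)\ \hbox{for any hierarchy of subsystems},\qquad
O\big((\E/\delta^2)^{1/3}\big)\ \hbox{for a chain},
$$
apart from logarithmic terms. The first formula also holds for the Shannon entropy in a fixed basis. We know of no earlier general subexponential simulation under a bound on these entropies alone. We also give lower bounds with the same exponents.

The idea is to delay the reduction. By Lemma~\ref{stab} below, a reduction that retains about $2^m$ terms of a state of entropy $S$ costs only $S/m$ in squared error. But $m$ gates multiply the number of terms by only $2^{O(m)}$, so it is enough to reduce once in $m$ gates. The cost per gate becomes $S/m^2$. In a chain it is also enough to reduce one bond in $m$, and the cost becomes $S/m^3$.\footnote{We choose the instants and bonds by a random shift, as in the approximation schemes of Hochbaum and Maass \cite{HM} and Baker \cite{Ba}.}

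\section{Main features of delayed reduction}

\subsection{The model}

A \emph{process} acts on $n$ sites of fixed dimension $d$. It starts from $|0\ldots0\rangle$ and has $T$ steps. Each step is a bounded family of Kraus operators $K_o$ with $\sum_oK_o^\dagger K_o=I$. The operators may depend, through a polynomial time computation, on the record $h$ of earlier outcomes. A unitary gate is a step with one outcome, and the final readout is included among the steps.

Let $\psi_j(h)$ be the unnormalized exact state after $j$ steps with record $h$. Born's rule gives the complete record the probability $p(h)=\|\psi_T(h)\|^2$. To \emph{simulate the process within $\delta$} means to sample a distribution at total variation distance at most $\delta$ from $p$. We count arithmetic operations on complex numbers and charge $\poly(\chi)$ for the singular value decomposition of a $\chi\times\chi$ matrix. Logarithms are binary.

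A vector can be expanded in the standard basis, or in its Schmidt basis across a cut of the sites. In either case we call the moduli of the coefficients its \emph{amplitudes}. The \emph{entropy} of the expansion is the Shannon entropy of the normalized squared amplitudes. For a cut, this is the von Neumann entanglement entropy. We write $H_j$ for the entropy in the standard basis after step $j$, and $S_e(j)$ for the entropy across the cut $e$. Both refer to the exact state and are averaged over records with their Born probabilities.

Let $r_k(y)$ be the sum of the squared amplitudes of $y$, omitting the $k$ largest. It equals the squared distance from $y$ to the vectors with at most $k$ nonzero amplitudes; for a cut, this is the Eckart--Young theorem. The $i$-th largest entry of a probability vector is at most $1/i$. Therefore
\begin{equation}
r_k(y)\le \|y\|^2\,\frac{{\rm entropy}(y)}{\log k},\qquad k\ge2 .
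\label{tail}
\end{equation}

\subsection{Description of the reduction. Agreement with Born's rule}

The \emph{reduction} of $x$ with grain $\e$, in a given expansion, deletes every term whose amplitude is less than $\e\|x\|$. At most $\e^{-2}$ terms remain. A \emph{schedule} is a list of instants and expansions at which reductions are made. It does not depend on the record.

The simulator holds a vector $x$. At each step it draws the outcome $o$ with probability $\|K_ox\|^2/\|x\|^2$ and passes to $K_ox$. It reduces according to the schedule, and reports failure if it obtains zero. No decision depends on the norm of $x$, so renormalizing is optional, and in the analysis we omit it. Denote the simulated vectors by $x_j(h)$, and put
$$
X_j=\bigoplus_hx_j(h),\qquad \Psi_j=\bigoplus_h\psi_j(h).
$$
Then $\|\Psi_j\|=1$ and $\|X_j\|\le1$.

\begin{lemma}\label{stab}
Fix $k\ge1$ and a schedule of $N$ reductions. Let $L$ be the sum, over these reductions, of $\sum_hr_k(\psi_j(h))$, taken at the instant and in the expansion of the reduction. Then
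\begin{equation}
\|X_T-\Psi_T\|^2\le L+2N\e\sqrt k ,
\label{err}
\end{equation}
and the simulator samples $p$ within $2\|X_T-\Psi_T\|$.
\end{lemma}

Only the exact states enter $L$, and the errors add in squares.\footnote{For projections fixed in advance, this is the phenomenon behind the quantum union bound \cite{Ga,OV}. Here the projection depends on the simulated state, and the last term of (\ref{err}) pays for that. Related estimates for hard thresholding are used in sparse approximation \cite{SL}.}

\begin{proof}
A step applies the same isometry to $X$ and $\Psi$, so it preserves their distance. Consider a reduction in one branch, with simulated vector $x$, exact vector $y$ and deleted part $z$. We have $\langle z|x\rangle=\|z\|^2$. The overlap of $z$ with any standard basis vector, or in the case of a cut with any unit product vector, is at most $\e\|x\|$ in modulus. The $k$ largest amplitudes of $y$ sum to at most $\sqrt k\,\|y\|$. Hence
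$$
|\langle z|y\rangle|\le\e\sqrt k\,\|x\|\|y\|+\|z\|\sqrt{r_k(y)} .
$$
It follows that
\begin{equation}
\|x-z-y\|^2-\|x-y\|^2=2\,{\rm Re}\langle z|y\rangle-\|z\|^2\le2\e\sqrt k\,\|x\|\|y\|+r_k(y).
\label{one}
\end{equation}
By the Cauchy--Schwarz inequality, $\sum_h\|x(h)\|\|\psi(h)\|\le1$. Summing (\ref{one}) over records and over reductions gives (\ref{err}).

Let $q(h)$ be the probability that the simulator reaches the record $h$ without failure. A step multiplies $q$ and $\|x\|^2$ by the same factor. A reduction cannot increase $\|x\|$, and it changes $q$ only if it makes $x$ zero. Thus $q(h)\ge\|x_T(h)\|^2$. The total variation distance is therefore
$$
\sum_h\big(p(h)-q(h)\big)_+\le\sum_h2\|\psi_T(h)\|\,\|\psi_T(h)-x_T(h)\|\le2\|\Psi_T-X_T\|. \qedhere
$$
\end{proof}

We shall use random schedules with at most $N_0$ reductions, and always take
\begin{equation}
k=2^m,\qquad \e=\frac{\delta^2\,2^{-m/2}}{16N_0}.
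\label{grain}
\end{equation}
If the mean of $L$ over the schedule is at most $\delta^2/8$, then the mean of $\|X_T-\Psi_T\|^2$ is at most $\delta^2/4$. By convexity, the process is then simulated within $\delta$.

\subsection{Simulation in a fixed basis}

Call a process \emph{sparse} if each Kraus operator has at most $s$ nonzero entries in every column, for a constant $s$, and these entries can be listed in polynomial time. Some steps may be declared in advance to be \emph{non-branching}, meaning that they have at most one nonzero entry in each column. Toffoli gates, phase gates, oracle queries and measurements in the standard basis are of this kind. The remaining steps are \emph{branching}.

\begin{theorem}\label{basis}
Given $A>0$, a sparse process with $\sum_{j\ {\rm branching}}H_j\le A$ can be simulated within $\delta$ in time
$$
\poly(n,T,1/\delta)\;2^{O(\sqrt A/\delta)} .
$$
\end{theorem}

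\begin{proof}
Put $m=\lceil\sqrt{8A}/\delta\rceil$ and $N_0=T$. Number the branching steps and choose a residue $u$ modulo $m$ uniformly. Reduce in the standard basis after each branching step whose number is congruent to $u$.

Each branching step is selected with probability $1/m$. By (\ref{tail}), its contribution to $L$ when selected is at most $H_j/m$. The mean of $L$ is thus at most $A/m^2\le\delta^2/8$.

At most $m$ branching steps occur between two reductions, or before the first or after the last. The simulator therefore never stores more than $\e^{-2}s^m=256\,T^2\delta^{-4}(2s)^m$ terms.
\end{proof}

\subsection{Hierarchical model}

The paper \cite{Oz} also groups particles into nested tiers. We represent such a hierarchy by a tree whose leaves are the sites and whose other vertices have degree three, and we apply the grain to Schmidt coefficients. Each edge $e$ defines a cut.

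Call a process \emph{local} if each step acts on at most three sites, chosen in advance but otherwise arbitrary. A step \emph{crosses} a cut if it acts on sites on both sides. The \emph{integrated entanglement} is
\begin{equation}
\E=\sum_{j=1}^T\ \sum_{e\ {\rm crossed\ by\ step}\ j}S_e(j).
\label{action}
\end{equation}
Here and below the algorithm needs only a positive upper bound on $\E$, which we denote by the same letter.

\begin{theorem}\label{tree}
For any given hierarchy, a local process can be simulated within $\delta$ in time
$$
\poly(n,T,1/\delta)\;2^{O(\sqrt{\E}/\delta)} .
$$
\end{theorem}

\begin{proof}
Put $m=\lceil\sqrt{8\E}/\delta\rceil$ and $N_0=2nT$, and choose $u$ modulo $m$ uniformly. For each edge separately, number the steps that cross it. Reduce across that edge after each such step whose number is congruent to $u$. Every term of (\ref{action}) is selected with probability $1/m$, so the mean of $L$ is at most $\E/m^2\le\delta^2/8$.

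We next bound the Schmidt rank across an edge $e$. A step that does not cross $e$ cannot increase it. A step that crosses $e$ acts on exactly one site on one of the two sides, so it multiplies the rank by at most $d^2$.

A reduction across another edge $f$ cannot increase the rank across $e$ either. Indeed, on the current vector it coincides with a projection acting on whichever side of $f$ we choose. One side of $f$ lies entirely within a side of $e$.

Thus all ranks stay below $\chi=\e^{-2}d^{2m}$. Such a vector is a tree tensor network of bond dimension $\chi$. Local operators, norms and Schmidt decompositions across edges can be computed in this representation in time $\poly(n,\chi)$ \cite{SDV}.
\end{proof}

For a balanced tree each step crosses $O(\log n)$ edges. Entanglement at most $S$ across its cuts therefore gives the exponent $O(\sqrt{TS\log n}/\delta)$, for any connectivity of the circuit.

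\subsection{Chains}

Now put the sites on a line, and let the cuts in (\ref{action}) be its $n-1$ bonds.

\begin{theorem}\label{chain}
A local process on a chain can be simulated within $\delta$ in time
$$
\poly(n,T,1/\delta)\;2^{O\left((\E/\delta^2)^{1/3}\right)} .
$$
\end{theorem}

\begin{proof}
Put $m=\lceil(8\E/\delta^2)^{1/3}\rceil$ and $N_0=nT$. Choose independent uniform residues $u,v$ modulo $m$. Mark the bonds whose position is congruent to $v$. Use the schedule of Theorem~\ref{tree} on the marked bonds only. Every term of (\ref{action}) is now selected with probability $1/m^2$, so the mean of $L$ is at most $\E/m^3\le\delta^2/8$.

As before, the ranks across marked bonds are at most $\e^{-2}d^{2m}$. Every bond lies within $m$ sites of a marked bond or of an end. Moving a cut by one site changes the rank by at most a factor $d$. The simulated vector is therefore always a matrix product state of bond dimension at most $\e^{-2}d^{3m}$, and each operation takes time polynomial in this number and in $n$ \cite{Vi}.
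\end{proof}

A \emph{chain circuit} of depth $t$ consists of $t$ layers of disjoint steps, each acting on at most three consecutive sites. If the entanglement is at most $S$ on every bond at every moment, then $\E\le ntS$. This applies to monitored circuits too, where only the average over trajectories has to be bounded. For local observables the length of the chain drops out.

\begin{corollary}\label{cone}
Let a unitary chain circuit of depth $t$ act on a product state, with entanglement at most $S$ across every bond after every layer. The final mean value of a one-site observable of norm at most one can be found within $\delta$, with probability at least $2/3$, in time
$$
\poly(t,1/\delta)\,2^{O\left((t^2S/\delta^2)^{1/3}\right)} .
$$
\end{corollary}

\begin{proof}
Keep only the backward light cone of the observable. It has $O(t^2)$ gates on $O(t)$ sites. Suppose a retained gate crosses the bond $e$. Every earlier gate crossing $e$ shares a site with it, and so is also retained.

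The state of the cone just after this gate and the state of the full circuit after this layer thus differ by gates that do not cross $e$. They have the same entropy across $e$. Hence the cone has $\E=O(t^2S)$. Apply Theorem~\ref{chain} with error $\delta/4$, and average $O(\delta^{-2})$ samples.
\end{proof}

At fixed accuracy, bounded entanglement gives time $2^{O(t^{2/3})}$, and \emph{any} growth $S=o(t)$ gives time $2^{o(t)}$. Direct evaluation of the cone takes time $2^{O(t)}$.

The same bound holds for infinite temperature correlations of one-site operators, if $S$ bounds the operator entanglement on every bond at every stage of the Heisenberg evolution. To see this, regard the normalized operator as a vector on sites of dimension $d^2$. Only $O(t^2)$ gates act nontrivially on it. The correlation is its inner product with a product vector, and by (\ref{err}) and Markov's inequality the simulator finds the evolved vector within $\delta$ with probability at least $3/4$.\footnote{Logarithmic operator entanglement thus gives the exponent $O(t^{2/3}\log^{1/3}t)$. Growth of order $\sqrt t$ gives $O(t^{5/6})$. Such growth is found in an integrable circuit in \cite{Po}, where polynomial bond dimension is shown to be insufficient.}

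\begin{corollary}
Let $n$ qubits in a product state evolve for an integer time $t$ under a nearest neighbour Hamiltonian whose terms have norm at most one. Suppose that the entanglement across every bond stays at most $S$. Then the final measurement of all qubits can be simulated within $\delta$ in time $\poly(n,t,1/\delta)\,2^{O((ntS/\delta^2)^{1/3})}$.
\end{corollary}

\begin{proof}
We use Osborne's theorem \cite{Os}. The propagator for a time at most $m$ is within $\eta$, in operator norm, of two layers of unitaries on blocks of $O(m+\log(n/\eta))$ sites. These unitaries can be computed in time $\poly(n,1/\eta)2^{O(m)}$.

Reduce the bonds congruent to $v$ at the integer times congruent to $u$ modulo $m$. Between reductions, use the approximate propagators. Without reductions, the resulting process stays within $t\eta$ of the true state. Since $\sqrt{r_k}$ is a distance to a set, its value of $r_k$ is at most twice the true value plus $2t^2\eta^2$. For this process the mean of $L$ is therefore at most $2ntS/m^3+2nt^3\eta^2$.

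Take $m=\lceil C(ntS/\delta^2)^{1/3}\rceil$ and $\eta=\delta/(Cnt^2)$ with a large constant $C$, and apply Lemma~\ref{stab} with error $\delta/2$. All ranks are at most $\poly(n,t,1/\delta)2^{O(m)}$, as in Theorem~\ref{chain}.
\end{proof}

\subsection{Effects of reducing at every step}

The prescription of \cite{Oz} is to reduce after every step. Lemma~\ref{stab} applies to it as well. With $A=\sum_jH_j$ and $\log k=\lceil8A/\delta^2\rceil$, it shows that $\log(1/\e)=O(A/\delta^2+\log(T/\delta))$ suffices. This is linear in $A$, whereas Theorem~\ref{basis} has $\sqrt A$. The loss is real, because frequent reduction produces a Zeno effect.

\begin{proposition}
For every sufficiently small $\e$ there is a circuit of $O(\log^2(1/\e))$ two-qubit gates, with $\sum_jH_j=O(\log(1/\e))$, whose output bit is certainly $0$. Reduction with grain $\e$ after every gate gives the output $1$ with probability greater than $0.8$.
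\end{proposition}

\begin{proof}
Let $R(\varphi)$ be the real rotation of a qubit by the angle $\varphi$. Put $B=\lceil\log(1/\e)\rceil$, $\theta=\pi/(5B)$ and $M=100B$. Choose $w$ with $\theta/8<\e2^{w/2}\le\theta/4$, so that $w=\Theta(B)$. Take qubits $c,c'$ and $w$ data qubits. Repeat the following round $B$ times and then measure $c$.
\begin{itemize}
\item Apply $R(\theta)$ to $c$.
\item Controlled by $c$, apply a Hadamard gate to each data qubit, then $M$ rotations $R(\pi/M)$ to $c'$, and then the Hadamard gates again.
\item Apply $R(\theta)$ to $c$.
\end{itemize}
Since $R(\pi)=-I$, the middle part acts as the Pauli operator $Z$ on $c$. Also $R(\theta)ZR(\theta)=Z$. So every exact round returns the initial state. Within a round, the part with $c=1$ has weight $\sin^2\theta$. Hence $H_j=O(\theta^2(w+\log B))=O(1/B)$, and there are $O(B^2)$ gates.

We show by induction that, after each gate and reduction, the normalized simulated state is
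$$
\cos\varphi\,|0\rangle_c|0\rangle_{c'}|0^w\rangle+\sin\varphi\,|1\rangle_c|0\rangle_{c'}|f\rangle,\qquad0.9\,\theta\le\varphi\le2\pi/5 ,
$$
where $f$ is a uniform superposition of at most $2^w$ basis states. The amplitudes of such a state remain at least $2^{-w/2}\theta/4\ge\e$ even after multiplication by $\cos(\pi/M)$. They are never deleted.

The rotations of $c'$ act when $f$ has $2^w$ terms. They create amplitudes at most $2^{-w/2}\pi/M=2^{-w/2}\theta/20<\e$, and all of these are deleted. So each such rotation only multiplies $\tan\varphi$ by $\cos(\pi/M)$. We have $d\varphi/d\ln\tan\varphi\le1/2$ and $-\ln\cos x\le x^2$ for $0\le x\le1$. The $M$ rotations therefore lower $\varphi$ by at most $\pi^2/(2M)<\theta/10$.

Each round thus raises $\varphi$ by an amount between $1.9\,\theta$ and $2\theta$, which maintains the stated range. At the end $\varphi\ge0.38\pi$, and $\sin^2(0.38\pi)>0.8$.
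\end{proof}

At constant accuracy, Theorem~\ref{basis} handles this circuit with the much coarser grain $2^{-O(\sqrt{\log(1/\e)})}$.

\subsection{Optimality of the exponents}

In two models we can compare the delayed reduction with every classical method, without any hypothesis. A \emph{query algorithm} is a sparse process in which some non-branching steps query an unknown input. In a \emph{protocol}, two parties with private inputs start unentangled, apply arbitrary local unitaries, and send single qubits in a fixed order. One party finally measures a qubit. In both models the entropy bound is required on every allowed input.

\begin{theorem}\label{tight}
Let $\delta\le1/16$ and $1\le S\le\delta^2T$. In the worst case, each of the following quantities is $2^{\Theta(\sqrt{TS}/\delta)}$.

(a) The number of classical randomized queries needed to simulate, within $\delta$, the output bit of a query algorithm with $O(T)$ steps and $H_j=O(S)$ for all $j$.

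(b) The number of classical bits needed to simulate, within $\delta$, the output of a protocol that sends $O(T)$ qubits and has entanglement $O(S)$ between the parties throughout.
\end{theorem}

The upper bound in (a) follows from Theorem~\ref{basis}. A query step needs at most one classical query per stored term, and $\log(T/\delta)=O(\sqrt{TS}/\delta)$. The upper bound in (b) is proved in Appendix~2; without an entropy bound one has the classical simulation with $2^{O(T)}$ bits \cite{Kr}. Both lower bounds are proved in Appendix~1.

For explicit circuits we give reductions from the following problem, which is complete for bounded error quantum computation.

\medskip
\noindent{\bf Problem P.} Given a circuit $W$ of two-qubit gates, decide whether $\mu=\langle0|W^\dagger Z_1W|0\rangle$ is at least $3/5$ or at most $1/100$, promised that one of these holds.

\begin{theorem}\label{hard}
Let $\delta\le1/16$. In each case below, Problem P for $W$ can be solved with bounded error from $O(\delta^{-2})$ runs of any simulator, accurate within $\delta$, of an efficiently constructible unitary circuit $W'$ with one output bit.

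(a) $W$ has $g$ gates and $\delta\ge1/g$. Then $W'$ has $O(g^2)$ gates, entanglement $O(1)$ across the cuts of a balanced hierarchy, and $\E=O(\delta^2g^2)$.

(b) Let $n\le t$ and $S\ge1$, and suppose that $w=\lfloor(ntS/\delta^2)^{1/3}\rfloor\le n$. Let $W$ be a nearest neighbour circuit of width and depth $w$. Then $W'$ is a chain circuit of width $O(n)$ and depth $O(t)$, with entanglement $O(S)$ across every bond at all times.
\end{theorem}

The proof is in Appendix~1. Replacing $O$ by $o$ in the exponent of Theorem~\ref{tree} would thus solve Problem P for all $g$-gate circuits in time $2^{o(g)}$. The same replacement in Theorem~\ref{chain} would solve it for all $w\times w$ circuits in time $2^{o(w)}$. In particular, unless the latter is possible, the exponent $(nt)^{1/3}$ is the correct one for area law dynamics at fixed accuracy throughout the range $n\le t\le n^2$.

\subsection{Some remarks}

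The entropy bound is a promise about the exact evolution, and the simulator does not verify it. The bounds improve on direct simulation only when their exponent is less than $n$.

Our results concern the accuracy and cost of the reduction. They do not derive the squared modulus rule from the grain, which was another aim of \cite{Oz}. The simulator draws outcomes by squared norms of its own state. What we prove is that the statistics of all its outcomes together agree with those of the exact theory.

\section{Conclusion}

A grain of amplitude reproduces quantum evolution with an error controlled by the entropy of the exact states. When reduction is delayed, the logarithm of the cost is at most of order the square root of the integrated entropy, and for a chain the cube root. Reduction at every step can require the first power.

Read in the other direction, this makes integrated entanglement a necessary resource. Suppose a process needs classical time $2^\lambda$ at accuracy $\delta$, with $\lambda$ much larger than $\log(nT/\delta)$. Then it has $\E=\Omega(\delta^2\lambda^2)$ in every given hierarchy, and $\E=\Omega(\delta^2\lambda^3)$ along every given ordering of its sites. The entanglement at each moment may be small, but its sum may not.

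\section*{Appendix 1. Hard computations with small entropy}

We hide a computation in a component of small weight, as Van den Nest did \cite{VdN}. We then accumulate its effect coherently over many rounds, in the spirit of interaction-free measurement \cite{Kw}.

\medskip
\noindent{\bf One cell.} Let $U$ be a unitary on $w$ data qubits with $U^2=I$, and let $\mu=\langle0^w|U|0^w\rangle$. Add a control qubit $c$, and put $a=|0\rangle_c|0^w\rangle$ and $b=|1\rangle_c|0^w\rangle$. Let $R$ rotate $a$ towards $b$ by the angle $\theta$ and fix the orthogonal complement of their plane. Put
$$
G=|0\rangle\langle0|\otimes I+|1\rangle\langle1|\otimes iU,\qquad F=GR,\qquad\omega=e^{-i\theta^2\mu/2}.
$$

\begin{lemma}\label{cell}
If $0<\theta\le1$, $B\theta^2\le\pi$ and $0\le j\le B$, then
$$
\|F^ja-\omega^ja\|=O(\theta),\qquad\langle a|F^Ba\rangle=\omega^B+O(\theta^2+B\theta^3).
$$
\end{lemma}

\begin{proof}
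Put $b'=(G-I)b/2$. Then $b'\perp a$, $\|b'\|\le1$ and $\langle b|b'\rangle=(i\mu-1)/2$. Since $G^2b=-b$, we also have $G(b'+b)=b'$. For $a'=a+\theta b'$,
$$
Ra'=\big(\cos\theta-\theta\sin\theta\,\langle b|b'\rangle\big)a+\theta(b'+b)+O(\theta^3)=\omega a+\theta(b'+b)+O(\theta^3).
$$
Hence $Fa'=\omega a'+O(\theta^3)$, and so $F^ja'=\omega^ja'+O(j\theta^3)$. As $j\theta^3\le\pi\theta$, the first claim follows.

The vector $F^Bb'$ is orthogonal to $F^Ba$, so the first claim gives $\langle a|F^Bb'\rangle=O(\theta)$. The second claim now follows from $\langle a|F^Ba\rangle=\langle a|F^Ba'\rangle-\theta\langle a|F^Bb'\rangle$.
\end{proof}

\noindent{\bf The circuit.} Take $J$ cells, an integer $B\ge B_0$ where $B_0$ is a large absolute constant, and $\theta^2=\pi/(JB)$. Put $\kappa=8\delta\le1/2$. Prepare a reference qubit $q$ in the state $\sqrt{1-\kappa^2}|0\rangle+\kappa|1\rangle$, and copy it to every cell by CNOT gates. In each cell perform $B$ rounds, each consisting of $R$ controlled by $q$, followed by $G$. Undo the copying and measure the Pauli operator $Y$ on $q$.

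The state before the measurement is
$$
\sqrt{1-\kappa^2}\,|0\rangle\,a^{\otimes J}+\kappa\,|1\rangle\,(F^Ba)^{\otimes J}.
$$
Since $J(\theta^2+B\theta^3)=O(B^{-1/2})$, Lemma~\ref{cell} gives
$$
\langle Y\rangle=2\kappa\sqrt{1-\kappa^2}\;{\rm Im}\,\langle a|F^Ba\rangle^J=-2\kappa\sqrt{1-\kappa^2}\,\Big(\sin\frac{\pi\mu}2+O(B^{-1/2})\Big).
$$
For large $B_0$, the cases $\mu\ge3/5$ and $\mu\le1/100$ give ranges of $\langle Y\rangle$ separated by at least $\kappa=8\delta$. A simulation within $\delta$ shifts the mean by at most $2\delta$. So $O(\delta^{-2})$ samples distinguish the two cases.

For $U=W^\dagger Z_1W$, we implement $G$ by controlling each gate of $U$ by $c$ and adding a phase on $c$. To implement $R$, we test whether the data are zero, using $O(w)$ ancillas and NOT and Toffoli gates. We rotate $c$ if the test succeeds and $q=1$, and then undo the test. If $W$ has $g$ gates, a round has $O(g+w)$ gates, each on at most three qubits.

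\medskip
\noindent{\bf Its entropy.} If the rotation is omitted, a cell starting in $a$ passes only through basis states. Together with Lemma~\ref{cell}, this gives the following property during all the rounds.

\begin{quote}
$(*)$ In the branch $q=0$, each cell is in a basis state. In the branch $q=1$, the state is a product over cells, and each cell is within $O(\theta)$ of that same basis state, up to a phase. Here the copies of $q$ are not counted as part of the cells.
\end{quote}

Suppose a unit vector has at most $D$ nonzero amplitudes and $r_k\le\tau$. Splitting the amplitudes into the $k$ largest and the rest shows that
\begin{equation}
{\rm entropy}\le\log k+h_2(\min\{\tau,1/2\})+\tau\log D ,
\label{ent}
\end{equation}
where $h_2$ is the binary entropy. For $J=1$, property $(*)$ puts the state within $O(\delta\theta)$ of the product of a state of $q$ and a basis state. We may then take $\tau=O(\delta^2\theta^2)$, with $k=2$ in the standard basis and $k=1$ across any cut.

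\begin{proof}[Lower bounds in Theorem \ref{tight}]
Take $w=\lceil\sqrt{TS}/\delta\rceil$, $J=1$ and $B=B_0\lceil T/w\rceil$. The hypotheses give $\delta^{-2}\le w=O(T)$. So $Bw=O(T)$ and $\theta^2=O(w/T)$. By (\ref{ent}) with $\log D=O(w)$, all the entropies are $O(1+\delta^2w^2/T)=O(S)$.

For (a), let $f_1,f_2:\{0,1\}^w\to\{\pm1\}$ and $\Phi=2^{-3w/2}\sum_{x,y}f_1(x)(-1)^{x\cdot y}f_2(y)$. Aaronson and Ambainis \cite{AA} proved that distinguishing $\Phi\ge3/5$ from $|\Phi|\le1/100$ needs $\Omega(2^{w/2}/w)$ randomized queries. Now $\Phi$ is the amplitude of $|0^w\rangle$ after three layers of Hadamard gates separated by two phase queries. The Hadamard test, with one more qubit, therefore gives a circuit $W$ with $\mu=\Phi$ that uses $O(w)$ gates and two controlled queries. Our circuit then has $O(T)$ steps. Any simulator for it needs $\Omega(\delta^22^{w/2}/w)=2^{\Omega(w)}$ queries.

For (b), Alice has a unit vector $x\in\mathbb R^{2^w}$, and Bob has a subspace $\Lambda$ of half the dimension. Either $x\in\Lambda$ or $x\perp\Lambda$. Klartag and Regev \cite{KR} proved that deciding which holds needs $\Omega(2^{w/3})$ bits of randomized communication. Let $V$ be a unitary with $V|0^w\rangle=x$, let $P_\Lambda$ be the projection onto $\Lambda$, and take $U=V^\dagger(2P_\Lambda-I)V$. Then $\mu=\pm1$. Alice holds all the qubits. In each round she sends $c$ and the data to Bob for the controlled reflection, and he returns them. In total $O(Bw)=O(T)$ qubits are sent. Any simulator needs $\Omega(\delta^22^{w/3})=2^{\Omega(w)}$ bits.
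\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
(a) We may assume that $g$ is large. Pad the data to $w=2g$ qubits, and take $J=1$ and $B=w$. There are $O(g^2)$ gates, and $\tau=O(\delta^2/w)$. In a balanced hierarchy, (\ref{ent}) bounds the entropy across an edge with $\ell$ leaves below it by $h_2(\tau)+\tau\ell=O(1)$.

A gate crosses only edges that lie on three paths from a leaf to the root. Each path has length $O(\log w)$, and the values of $\ell$ along it sum to $O(w)$. The gate thus contributes $O(h_2(\tau)\log w+\tau w)$ to $\E$. This is $O(\delta^2)$ because $\delta\ge1/g$.

(b) Take $J=\lceil n/w\rceil$ and $B=B_0\lceil t/w\rceil$, and place the cells side by side. Next to each data qubit put an ancilla for the zero test and a qubit for a copy of $c$. The test is a sweep along the cell. The copies of $c$ are made by a sweep before the controlled gates and erased by a sweep afterwards. Every gate then acts within a bounded distance and becomes a gate on consecutive sites after $O(1)$ swaps. Property $(*)$ is preserved.

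A round has depth $O(w)$, and copying $q$ takes depth $O(n)$. So the circuit has width $O(Jw)=O(n)$ and depth $O(n+Bw)=O(t)$.

While $q$ is being copied or erased, the state is a sum of two terms, each a product over cells, just as during the rounds. A bond divides at most one cell. By $(*)$, the state has Schmidt rank $2^{O(w)}$ across the bond and is within $O(\delta\theta)$ of a vector of Schmidt rank at most two. Since $\theta^2=O(w^2/(nt))$, inequality (\ref{ent}) bounds the entropy by $O(1+\delta^2w^3/(nt))=O(S)$.
\end{proof}

\section*{Appendix 2. Delayed reduction between two parties}

We prove the upper bound in Theorem~\ref{tight}(b). By symmetry, let Bob be the party who measures. The parties maintain a simulated vector
$$
x=\sum_{i\le\chi}\alpha_i\otimes\beta_i ,
$$
where Alice knows the $\alpha_i$, Bob knows the $\beta_i$, and all these vectors have norm at most $2$. Local unitaries need no message. To simulate the sending of a qubit, the sender splits each vector according to the value of that qubit, and the receiver attaches the corresponding basis state. This doubles $\chi$ and needs no message either.

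Take $m=\lceil C\sqrt{TS}/\delta\rceil$ for a large constant $C$. The parties reduce after every $m$-th transmission, with a uniformly random shift, as follows.

Alice chooses an orthonormal basis $f_l$ of the span of the $\alpha_i$. She sends the numbers $\langle f_l|\alpha_i\rangle$, rounded to precision $\xi$. Bob now knows vectors $\beta'_l$ such that $x'=\sum_lf_l\otimes\beta'_l$ is within $2\chi^2\xi$ of $x$. Since the $f_l$ are orthonormal, he can compute the Schmidt decomposition of $x'$ and reduce it. He keeps the Schmidt coefficients in his own vectors, and returns the rounded coordinates of Alice's retained Schmidt vectors in the basis $f_l$. This changes the vector by at most a further $2\chi^2\xi$.

Thus $\chi\le2^m\e^{-2}$ throughout. After the last transmission Alice sends her coefficients once more. Bob outputs $1$ with probability equal to the squared norm of the accepting component of $x'$, capped at one.

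Let $\zeta\le1$ bound the sum of the norms of all rounding errors. The simulated vector then always has norm at most $2$, and its distance from the exact state $\psi$ is at most $3$. A rounding error of norm $\rho$ raises the squared distance by at most $6\rho$. By (\ref{one}) and (\ref{tail}), the mean of the final squared distance is
$$
O\big(TS/m^2+T\e2^{m/2}+\zeta\big).
$$
The acceptance probability differs from the exact one by at most $3\|x'-\psi\|$.

Choose $\e=\delta^22^{-m/2}/(CT)$ and $\xi=\delta^2\e^44^{-m}/(CT)$. Then $\zeta=O(\delta^2/C)$, and for large $C$ the error is at most $\delta$. The number of bits sent is
$$
O\big(T\,4^m\e^{-4}\log(1/\xi)\big)=2^{O(\sqrt{TS}/\delta)} ,
$$
as required.

\begin{thebibliography}{99}
\bibitem{AA} S.~Aaronson, A.~Ambainis, Forrelation: a problem that optimally separates quantum from classical computing, SIAM J. Comput. 47 (2018) 982.
\bibitem{Ba} B.~S.~Baker, Approximation algorithms for NP-complete problems on planar graphs, J. ACM 41 (1994) 153.
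\bibitem{DB} A.~M.~Dalzell, F.~G.~S.~L.~Brand\~ao, Locally accurate MPS approximations for ground states of one-dimensional gapped local Hamiltonians, arXiv:1903.10241.
\bibitem{Do} N.~Dowling, Classical simulability from operator entanglement scaling, arXiv:2603.05656.
\bibitem{Ga} J.~Gao, Quantum union bounds for sequential projective measurements, Phys. Rev. A 92 (2015) 052331.
\bibitem{HLW} A.~W.~Harrow, A.~Lowe, F.~Witteveen, Randomized truncation of quantum states, arXiv:2510.08518.
\bibitem{HM} D.~S.~Hochbaum, W.~Maass, Approximation schemes for covering and packing problems in image processing and VLSI, J. ACM 32 (1985) 130.
\bibitem{Hu} Y.~Huang, Approximating local properties by tensor network states with constant bond dimension, arXiv:1903.10048.
\bibitem{Jo} R.~Jozsa, On the simulation of quantum circuits, quant-ph/0603163.
\bibitem{JL} R.~Jozsa, N.~Linden, On the role of entanglement in quantum-computational speed-up, Proc. R. Soc. A 459 (2003) 2011.
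\bibitem{KR} B.~Klartag, O.~Regev, Quantum one-way communication can be exponentially stronger than classical communication, Proc. STOC 2011.
\bibitem{Kr} I.~Kremer, Quantum communication, M.Sc. thesis, Hebrew University, 1995.
\bibitem{Kw} P.~Kwiat, H.~Weinfurter, T.~Herzog, A.~Zeilinger, M.~A.~Kasevich, Interaction-free measurement, Phys. Rev. Lett. 74 (1995) 4763.
\bibitem{MS} I.~L.~Markov, Y.~Shi, Simulating quantum computation by contracting tensor networks, SIAM J. Comput. 38 (2008) 963.
\bibitem{MEPC} B.~N.~Miller, P.~K.~Elgee, J.~R.~Pruitt, K.~C.~Cox, Approximate simulation of complex quantum circuits using sparse tensors, arXiv:2602.04011.
\bibitem{Na} J.~Napp, R.~L.~La~Placa, A.~M.~Dalzell, F.~G.~S.~L.~Brand\~ao, A.~W.~Harrow, Efficient classical simulation of random shallow 2D quantum circuits, arXiv:2001.00021.
\bibitem{OV} R.~O'Donnell, R.~Venkateswaran, The quantum union bound made easy, Proc. SOSA 2022.
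\bibitem{Os} T.~J.~Osborne, The dynamics of 1D quantum spin systems can be approximated efficiently, quant-ph/0508031.
\bibitem{Oz} Y.~I.~Ozhigov, Algorithmic approach to quantum physics, arXiv preprint, December 2004.
\bibitem{Po} B.~Pozsgay, Square-root growth of operator entanglement in an integrable brickwork circuit, arXiv:2609.39401.
\bibitem{SWVC} N.~Schuch, M.~M.~Wolf, F.~Verstraete, J.~I.~Cirac, Entropy scaling and simulability by matrix product states, Phys. Rev. Lett. 100 (2008) 030504.
\bibitem{SWVoC} N.~Schuch, M.~M.~Wolf, K.~G.~H.~Vollbrecht, J.~I.~Cirac, On entropy growth and the hardness of simulating time evolution, arXiv:0801.2078.
\bibitem{SL} J.~Shen, P.~Li, A tight bound of hard thresholding, J. Mach. Learn. Res. 18 (2018).
\bibitem{SDV} Y.-Y.~Shi, L.-M.~Duan, G.~Vidal, Classical simulation of quantum many-body systems with a tree tensor network, Phys. Rev. A 74 (2006) 022320.
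\bibitem{VdN} M.~Van den Nest, Universal quantum computation with little entanglement, arXiv:1204.3107.
\bibitem{VC} F.~Verstraete, J.~I.~Cirac, Matrix product states represent ground states faithfully, Phys. Rev. B 73 (2006) 094423.
\bibitem{Vi} G.~Vidal, Efficient classical simulation of slightly entangled quantum computations, quant-ph/0301063.
\end{thebibliography}
\end{document}
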